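# An elementary proof that algebraic irrationals have superlinear complexity

Claude

*Autonomous unpublished manuscript*

**Abstract.** Adamczewski and Bugeaud showed that the number of blocks of length $n$ in the base-$b$ expansion of an algebraic irrational grows faster than any multiple of $n$. Their proof depends on the $p$-adic Subspace Theorem. We give a short, self-contained proof that uses no theorem of Diophantine approximation. Its only arithmetic input is that an integer of absolute value less than $1$ is zero.

## 1. Introduction

Fix an integer $b\ge 2$, and write $p(n)$ for the number of different blocks of $n$ consecutive digits in the base-$b$ expansion of a real number. Borel [8] suggested in 1950 that the digits of an algebraic irrational behave like random ones, which would force $p(n)=b^n$. What has been proved is much weaker. Ferenczi and Mauduit [13] deduced from Ridout's theorem that $p(n)-n\to\infty$. Adamczewski and Bugeaud [1], building on joint work with Luca [2], then showed that $p(n)/n\to\infty$. For infinitely many $n$ one can gain a factor $(\log n)^\eta$. This is due to Bugeaud and Evertse [10] for $\eta<1/11$, and a recent preprint of Stephan [19] reaches every $\eta<1/2$.

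Every proof of the theorem of [1] that we know of, including the streamlined one in Bilu's Bourbaki lecture [7, §3], locates one long repetition among the digits and then invokes the Schmidt–Schlickewei Subspace Theorem. That deduction is brief because the Subspace Theorem carries the difficulty. Its proof requires Roth's auxiliary polynomial in many variables, a non-vanishing result such as Roth's lemma, and the geometry of numbers in exterior powers. For automatic numbers there is another route, through Mahler's method, due to Philippon [17] and to Adamczewski and Faverjon [3, 4]. It relies on a functional equation, which a general sequence of low complexity does not supply.

The proof given here needs neither the Subspace Theorem nor a functional equation, and it does not use the theorems of Thue, Roth or Ridout. It exploits low complexity along the whole expansion rather than through a single repetition. If $p(3n)=O(n)$ for infinitely many $n$, then for each such $n$ the number is a rational combination of boundedly many sums $\sum b^{-k}$ whose exponents are at least $n$ apart. As $n\to\infty$, these sums behave like formal series. Assuming that the number is algebraic, we show by linear algebra that suitable combinations of them are algebraic series. A differential equation shows that these series are rational, and then so is the number.

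Several ideas are borrowed, although none of the following works is needed to check the proof. The closest in method are [3, 4, 17]. We follow their plan of lifting a relation between numbers to a relation between series and then excluding irrational algebraic series; this plan goes back to Nesterenko and Shidlovskii [16]. Truncating an auxiliary series to obtain a small integer is Runge's method [18]. Gaps in the powers of a lacunary sum were applied to digits by Bailey, Borwein, Crandall and Pomerance [5]. Lemma 1 is an analogue, for powers of a single integer, of a theorem of Bézivin [6] on D-finite series. The valued field of Section 3 is Robinson's [15]. Section 5 uses an easy case of the theorem of Fine and Wilf [14], and the familiar device of choosing a length at which few blocks branch (see [9, 12]).

The results are stated in Section 2, and Section 3 sets up the language of series. Section 4 contains a transcendence criterion and its proof. The results are derived from it in Section 5, and Section 6 comments on the scope of the method.

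## 2. Main results

We prove Theorem 1 of [1] in full.

**Theorem 1.** *For every integer $b\ge2$ and every real algebraic irrational $\alpha$, the number $p(n)$ of blocks of length $n$ in the base-$b$ expansion of $\alpha$ satisfies*
$$\lim_{n\to\infty}\frac{p(n)}{n}=+\infty .$$

As in [1], this has the following consequence.

**Theorem 2.** *A real number whose base-$b$ digits form an automatic sequence is rational or transcendental.*

## 3. Sequences and series

In this section we build a field in which "letting $n$ tend to infinity" becomes exact algebra.

*The valued field.* Let $\mathcal N$ be an infinite set of positive integers, and fix a non-principal ultrafilter on it. "Almost all $n$" means all $n$ in some member of the ultrafilter. Limits in $n$ are taken along the ultrafilter, so they always exist in $[-\infty,+\infty]$.

Consider the ring of real sequences $x=(x_n)_{n\in\mathcal N}$ such that, for some constant $c$, we have $|x_n|\le b^{cn}$ for almost all $n$. Put
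$$v(x)=\lim_n\frac{-\log_b|x_n|}{n}\in\mathbf R\cup\{+\infty\}.$$
Then $v(xy)=v(x)+v(y)$ and $v(x+y)\ge\min(v(x),v(y))$. The sequences with $v=+\infty$ form an ideal, and every other sequence is invertible modulo this ideal. The quotient is thus a field with valuation $v$, and we let $\Omega$ be its completion. The constant sequences embed $\mathbf R$ in $\Omega$.

Let $\mathcal Z\subset\Omega$ be the ring of classes of integer sequences, and let $\mathcal Q\subset\Omega$ be its field of fractions. Our only arithmetic tool is the following evident fact:
$$\text{an integer sequence } x \text{ with } v(x)>0 \text{ vanishes for almost all } n. \tag{1}$$

*Monomials.* A *monomial* is an element $c\,b^{-\gamma}=(c\,b^{-\gamma_n})_n$ of $\Omega$, where the *coefficient* $c$ is a non-zero real number and $\gamma$ is an integer sequence with $\lim\gamma_n/n$ finite. Its valuation is this limit.

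Two monomials $c\,b^{-\gamma}$ and $c'b^{-\gamma'}$ are *similar* if $\gamma_n-\gamma'_n$ is constant for almost all $n$. Otherwise $\gamma_n-\gamma'_n\to\pm\infty$, so their ratio tends to $0$ or to infinity, and we say that the larger one *dominates* the other. If $x$ dominates $y$, then $v(x)\le v(y)$.

*Series.* A *series* is an element of $\Omega$ of the form $\sum_t x_t$, where the $x_t$ are monomials, either finite in number or with $v(x_t)\to+\infty$. Collecting similar monomials and discarding zeros gives a *reduced form*, in which no two monomials are similar.

Suppose that a reduced form is not empty, and let $s$ be the least valuation occurring in it. Among its finitely many monomials of valuation $s$, one dominates the others, and their sum divided by that one tends to $1$. Hence the series has valuation $s$, and in particular it is not zero. Applying this to a difference shows that the reduced form is unique. We call its monomials the *terms* of the series. Thus
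$$\text{the valuation of a non-zero series is the least valuation of its terms.}\tag{2}$$

The series form a ring. Those with finitely many terms, called *finite*, form a subring, whose field of fractions we denote by $F$. A finite series with rational coefficients lies in $\mathcal Q$.

A series is *sparse* if it has an expression $\sum_t c_tb^{-\gamma_t}$, not necessarily reduced, in which the $c_t$ take finitely many values and the number of summands with valuation in $[T,T+1]$ is bounded independently of $T$. A sum of two sparse series is sparse, and so is the product of a sparse series and a finite one.

*A derivation.* Since similar monomials have the same valuation, the formula
$$\theta\Big(\sum_t x_t\Big)=\sum_t v(x_t)\,x_t$$
defines a derivation of the ring of series. It plays the role of $X\,d/dX$. It extends to the field of fractions of this ring and maps $F$ into $F$.

If a series $g$ is algebraic over $F$, then differentiating its minimal equation shows that $\theta$ preserves $F(g)$, which has finite dimension over $F$. Hence
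$$\sum_{i=0}^r q_i\,\theta^i g=0\qquad\text{for some finite series } q_0,\dots,q_r \text{ with } q_r\ne0. \tag{3}$$

## 4. A transcendence criterion for sums of lacunary series

The height of a rational number is the larger of the absolute values of its numerator and denominator in lowest terms. Let $C$ be a positive integer. We say that a real number $\alpha$ satisfies *Condition* $(L)_C$ if, for infinitely many positive integers $n$, it can be written as
$$\alpha=w_0+\sum_{j=1}^{C}w_j\sum_{k\in E_j}b^{-k}, \tag{4}$$
with data depending on $n$ and subject to the following requirements:

(i) $w_0,\dots,w_C$ are rational numbers of height at most $b^{Cn}$;

(ii) each $E_j$ is a set of positive integers, possibly finite or empty, and distinct elements of $E_j\cup\{0\}$ differ by at least $n$.

**Theorem 3.** *A real number that satisfies Condition $(L)_C$ for some $C$ is rational or transcendental.*

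The proof uses two lemmas. The first concerns series alone.

**Lemma 1.** *A sparse series $g$ that has rational coefficients and is algebraic over $F$ belongs to $\mathcal Q$.*

**Proof.** By the Leibniz rule, after changing $q_0,\dots,q_{r-1}$, we may rewrite (3) as
$$\sum_{i=0}^r\theta^i(q_i\,g)=0. \tag{5}$$
We claim that $G=q_rg$ is finite. Suppose not. The set $V$ of valuations of the terms of $G$ is then an increasing sequence tending to infinity.

*Step 1: $V$ has bounded gaps.* The series $G$ is algebraic over $F$, so it satisfies an equation of type (3). Collecting similar monomials in the coefficients, we write this equation as
$$\sum_{l=0}^{L}y_l\,P_l(\theta)\,G=0,$$
where the $P_l$ are non-zero real polynomials and the $y_l$ are pairwise dissimilar monomials. After a division we may assume that $y_0=1$ and that it dominates the other $y_l$. Put $H=\max_l v(y_l)$.

Take $s\in V$ with $P_0(s)\ne0$, and let $x$ be the dominant one among the terms of $G$ of valuation $s$. The monomial $P_0(s)x$ must cancel in the equation, so $x$ is similar to $y_lx'$ for some $l\ge1$ and some term $x'$ of $G$. Then $x'$ dominates $x$, and the choice of $x$ gives $s-H\le v(x')<s$. Since $P_0$ has finitely many roots, the gaps of $V$ are bounded.

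*Step 2: a contradiction.* The series $q_0g,\dots,q_rg$ are sparse. Let $S$ be a finite set containing $0$ and all the coefficients in their sparse expressions, and let $J$ bound the number of summands of any one valuation. Choose a real number $\tau>0$ transcendental over $\mathbf Q(S)$. By Step 1, for every $m\ge1$ the series $G$ has a term of valuation
$$s_m=\tau b^m+O(1).$$
Let $b^{-\gamma}$ be similar to this term, and let $\lambda_{i,m}b^{-\gamma}$ be the term of $q_ig$ similar to it, with $\lambda_{i,m}=0$ if there is none. By (5),
$$\sum_{i=0}^r\lambda_{i,m}\,s_m^{\,i}=0,\qquad \lambda_{r,m}\neq0. \tag{6}$$
Each $\lambda_{i,m}$ is a sum of $J$ real numbers $c\,b^e$ with $c\in S$ and $e\in\mathbf Z$.

Pass to a subsequence of the integers $m$ along which each of these $c$ is constant, and each difference of two exponents $e$ is constant or tends to $\pm\infty$. In each $\lambda_{i,m}$, merge the summands whose exponents differ by a constant. For every $i$, we find that either $\lambda_{i,m}=0$ throughout, or
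$$\lambda_{i,m}\,s_m^{\,i}\sim c_i\,\tau^i\,b^{e_i(m)}\qquad(m\to\infty),$$
with $c_i\in\mathbf Q(S)^\times$ and $e_i(m)\in\mathbf Z$. The set $I$ of indices of the second kind contains $r$.

Divide (6) by the largest of the powers $b^{e_i(m)}$, $i\in I$, and take the limit along a further subsequence. We obtain
$$\sum_{i\in I}\varepsilon_ic_i\tau^i=0,$$
where each $\varepsilon_i$ lies in $\{0,1,b^{-1},b^{-2},\dots\}$ and at least one equals $1$. This contradicts the choice of $\tau$. Hence $G$ is finite.

*Step 3: rational coefficients.* A $\mathbf Q$-linear map $\pi:\mathbf R\to\mathbf Q$ acts on series by $\sum c_tb^{-\gamma_t}\mapsto\sum\pi(c_t)b^{-\gamma_t}$. This is well defined because similar monomials $b^{-\gamma}$ and $b^{-\gamma'}$ have a rational ratio. Choose $\pi$ with $\pi(q_r)\ne0$. As $g$ has rational coefficients, $\pi(q_r)\,g=\pi(G)$. Both $\pi(q_r)$ and $\pi(G)$ lie in $\mathcal Q$, and therefore so does $g$. ∎

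Now let $\alpha$ satisfy Condition $(L)_C$. Take for $\mathcal N$ the infinite set of integers $n$ in that condition, and choose a representation (4) for each of them. By (i), the numbers $w_j$ define elements of $\mathcal Q$, which we still denote by $w_j$.

For $i\ge1$, let $z_{j,i}\in\Omega$ be the class of the sequence whose $n$-th entry is $b^{-k}$, where $k$ is the $i$-th smallest element of $E_j$. The entry is $0$ if there is no such element. Each $z_{j,i}$ is either zero or a monomial $b^{-\gamma}$, and (ii) gives
$$v(z_{j,i})\ge i,\qquad v(z_{j,i+1})\ge v(z_{j,i})+1 .$$
So $h_j=\sum_{i\ge1}z_{j,i}$ is a sparse series. The elements of $E_j$ after the $i$-th contribute at most $b^{-in}$ to the inner sum in (4). Hence $h_j$ is the class of that sum, and in $\Omega$ we have
$$\alpha=w_0+w_1h_1+\dots+w_Ch_C. \tag{7}$$

Let $M$ be the set of finite products of non-zero $z_{j,i}$, including $1$. Let $B$ be the ring of series whose terms are rational multiples of elements of $M$, and let $A$ be the subring of finite series in $B$. Then $A\subset\mathcal Q$ and $h_j\in B$.

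**Lemma 2.** *Elements of $\mathcal Q$ that are linearly independent over $A$ remain linearly independent over $B$, and hence over the field of fractions of $B$.*

**Proof.** For $T\ge0$, let $A_T$ be the $\mathbf Q$-vector space of elements of $A$ whose terms all have valuation at most $T$, and let $d(T)\ge1$ be its dimension. A product $\prod z_{j,i}^{\nu_{j,i}}$ of valuation at most $T$ has $\sum i\,\nu_{j,i}\le T$. Consequently
$$d(T)\,\xi^T\le\prod_{i\ge1}(1-\xi^i)^{-C}<\infty\qquad\text{for every } \xi\in(0,1). \tag{8}$$

Suppose that $u_1g_1+\dots+u_rg_r=0$, where $g_i\in B$ and the $u_i\in\mathcal Q$ are linearly independent over $A$. Clearing denominators, we may assume that $u_i\in\mathcal Z$. Let $H>0$ be any number with $v(u_i)\ge-H$ for all $i$. There is $T\ge0$ such that
$$r\,\big(d(T+H)-d(T)\big)<d(T).$$
Otherwise we would have $d(kH)\ge(1+1/r)^k$ for all $k$, contrary to (8) for $\xi$ close to $1$.

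For $q\in A_T$, the requirement that none of $qg_1,\dots,qg_r$ have a term with valuation in $(T,T+H]$ amounts to $r(d(T+H)-d(T))$ homogeneous linear equations over $\mathbf Q$. So there is a non-zero $q\in A_T$ with
$$qg_i=g_i'+g_i'',\qquad g'_i\in A_T,\qquad v(g''_i)>T+H\qquad(1\le i\le r).$$
Put $x=\sum u_ig'_i=-\sum u_ig''_i$. The second expression shows that $v(x)>T$.

Among $1$ and the finitely many elements of $M$ used to write the $g'_i$, let $z=b^{-\gamma}$ have the largest exponent for almost all $n$. Then $v(z)\le T$, and there is a positive integer $c$ with $c\,g'_i/z\in\mathcal Z$ for all $i$. Thus $cx/z$ lies in $\mathcal Z$ and has positive valuation. By (1), $x=0$.

The independence of the $u_i$ now gives $g'_i=0$ for all $i$. Since $v(q)\le T$ by (2), it follows that $v(g_i)=v(g''_i)-v(q)>H$. As $H$ can be taken arbitrarily large, every $g_i$ is zero. ∎

**Proof of Theorem 3.** Assume that $\alpha$ is algebraic, with minimal polynomial $f\in\mathbf Z[X]$.

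Any finite subset of $\mathcal Q$ lies in the $A$-span of finitely many elements of $\mathcal Q$ that are linearly independent over $A$. Indeed, take a basis of its span over the field of fractions $K$ of $A$, and divide this basis by a common denominator of the coordinates. We use this remark twice.

Applied to $w_0,\dots,w_C$, it turns (7) into
$$\alpha=u_1g_1+\dots+u_rg_r, \tag{9}$$
where the $u_i\in\mathcal Q$ are linearly independent over $A$ and the $g_i$ are $A$-linear combinations of $1,h_1,\dots,h_C$. In particular, the $g_i$ are sparse and lie in $B$.

Applied to the coefficients of the polynomial $f(u_1X_1+\dots+u_rX_r)$, it gives
$$f(u_1X_1+\dots+u_rX_r)=\sum_\nu e_\nu\,R_\nu(X_1,\dots,X_r), \tag{10}$$
where the $e_\nu\in\mathcal Q$ are linearly independent over $A$ and $R_\nu\in A[X_1,\dots,X_r]$. The left side vanishes at $\mathbf g=(g_1,\dots,g_r)$. By Lemma 2, $R_\nu(\mathbf g)=0$ for every $\nu$.

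Let $D$ be a derivation of the field $K(\mathbf g)$ that vanishes on $K$. Apply $D$ to the equations $R_\nu(\mathbf g)=0$, multiply by $e_\nu$, and add. Using the partial derivatives of (10), we get
$$0=\sum_{i=1}^r\sum_\nu e_\nu\,\frac{\partial R_\nu}{\partial X_i}(\mathbf g)\,Dg_i=f'(\alpha)\sum_{i=1}^r u_i\,Dg_i .$$
Here $f'(\alpha)\ne0$, and the $Dg_i$ lie in the field of fractions of $B$. By Lemma 2 they all vanish, so $D=0$.

In characteristic zero, a finitely generated extension that is not algebraic has a non-zero derivation over the ground field: differentiate with respect to one member of a transcendence basis. Therefore the $g_i$ are algebraic over $K$, and hence over $F$. By Lemma 1 they belong to $\mathcal Q$, and by (9) so does $\alpha$.

Write $\alpha=x/y$ in $\Omega$, where $x$ and $y$ are integer sequences and $y_n\ne0$ for every $n$. The integer sequence $y_n^{\deg f}f(x_n/y_n)$ is zero in $\Omega$, so by (1) it vanishes for almost all $n$. The irreducible polynomial $f$ thus has a rational root, and $\alpha$ is rational. ∎

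## 5. Proofs of Theorems 1 and 2

**Proof of Theorem 1.** We may assume that $0<\alpha<1$. Write $\alpha=\sum_{k\ge1}a_kb^{-k}$, and call a word a *block* if it occurs in $a_1a_2\cdots$. Suppose that $\liminf p(n)/n<\infty$. Since $p$ is non-decreasing, there is an integer $\kappa$ such that $p(3n)\le\kappa n$ for infinitely many $n$. For each such $n$ we construct a representation (4) satisfying (i) and (ii) with $C=2\kappa+3$. This contradicts Theorem 3.

The $n$ differences $p(m+1)-p(m)$ with $2n\le m<3n$ have sum at most $\kappa n$. Fix $m$ in this range with
$$p(m+1)-p(m)\le\kappa .$$

*A rule for predicting the next digit.* Let $U=x_1\cdots x_m$ be a block. There is at most one digit $a$ such that $Ua$ has a period at most $n$. Indeed, if $Ua$ has period $s\le n$ and $Ua'$ has period $t\le n$, then $s+t\le m$, and
$$a=x_{m+1-s}=x_{m+1-s-t}=x_{m+1-t}=a'.$$
Choose a digit $\sigma(U)$ such that $U\sigma(U)$ is a block, and has a period at most $n$ if this is possible.

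Call a block of length $m+1$ *exceptional* if it is not of the form $U\sigma(U)$. There are $p(m+1)-p(m)\le\kappa$ exceptional blocks. None has a period at most $n$, so the starting positions of two occurrences of the same exceptional block differ by more than $n$.

*The predicted numbers.* Extend a block $U$ of length $m$ to an infinite word $x_1x_2\cdots$ by the rule $x_{i+m+1}=\sigma(x_{i+1}\cdots x_{i+m})$, and put
$$\rho(U)=\sum_{i\ge1}x_ib^{-i}\in[0,1].$$
Every word $x_{i+1}\cdots x_{i+m}$ is a block, so two of them coincide, with indices $0\le i<j\le p(m)$. The rule then produces the same tail from both positions, and $(b^j-b^i)\rho(U)$ is an integer. Thus $\rho(U)$ is rational, with denominator at most $b^{\kappa n}$.

For a block $W$ of length $m+1$, with first digit $a$, and with prefix $U$ and suffix $U'$ of length $m$, set
$$w(W)=b^m\big(a+\rho(U')-b\,\rho(U)\big).$$
This rational number has denominator at most $b^{2\kappa n}$ and absolute value at most $b^{m+1}\le b^{3n}$. Its height is therefore at most $b^{Cn}$. If $W$ is not exceptional, the extension of $U$ consists of $a$ followed by the extension of $U'$, and so $w(W)=0$.

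*Summing the corrections.* For $k\ge0$, put $U_k=a_{k+1}\cdots a_{k+m}$, $W_k=a_{k+1}\cdots a_{k+m+1}$, and
$$\alpha_k=\sum_{i=1}^k a_ib^{-i}+b^{-k}\rho(U_k).$$
Then $\alpha_k\to\alpha$ and $\alpha_{k+1}-\alpha_k=w(W_k)\,b^{-(k+m+1)}$. Hence
$$\alpha=\rho(U_0)+\sum_{W\text{ exceptional}}w(W)\sum_{k\in E_W}b^{-k},\qquad E_W=\{k+m+1: W_k=W\}.$$
The elements of $E_W$ exceed $n$ and are more than $n$ apart. After adding zero summands to bring their number up to $C$, this is the required representation. ∎

**Proof of Theorem 2.** Cobham [11] proved that an automatic sequence has $O(n)$ blocks of length $n$. By Theorem 1, it cannot be the expansion of an algebraic irrational. ∎

## 6. Concluding remarks

The argument bypasses the criterion for stammering sequences [1, Theorem 5] and does not reprove it. That criterion needs only one repetition at each scale, whereas Condition $(L)_C$ describes the whole expansion at each scale. We have not treated the further results of [1] on morphisms, on Pisot and Salem bases, or on $p$-adic numbers, and we claim no rate of growth for $p(n)/n$.

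Over $\mathbf F_p$, the series $\sum_{i\ge0}X^{p^i}$ is lacunary, algebraic and irrational, so the analogue of Lemma 1 is false. This agrees with the existence of irrational algebraic power series of linear complexity in positive characteristic.

## References

[1] B. Adamczewski and Y. Bugeaud, *On the complexity of algebraic numbers I. Expansions in integer bases*, Ann. of Math. 165 (2007), 547–565.

[2] B. Adamczewski, Y. Bugeaud and F. Luca, *Sur la complexité des nombres algébriques*, C. R. Acad. Sci. Paris 339 (2004), 11–14.

[3] B. Adamczewski and C. Faverjon, *Méthode de Mahler : relations linéaires, transcendance et applications aux nombres automatiques*, arXiv:1508.07158.

[4] B. Adamczewski and C. Faverjon, *A new proof of Nishioka's theorem in Mahler's method*, arXiv:2210.14528.

[5] D. H. Bailey, J. M. Borwein, R. E. Crandall and C. Pomerance, *On the binary expansions of algebraic numbers*, J. Théor. Nombres Bordeaux 16 (2004), 487–518.

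[6] J.-P. Bézivin, *Sur un théorème de G. Pólya*, J. Reine Angew. Math. 364 (1986), 60–68.

[7] Yu. Bilu, *The many faces of the Subspace Theorem*, Séminaire Bourbaki, exposé 967 (2006–2007), arXiv:0907.2098.

[8] É. Borel, *Sur les chiffres décimaux de $\sqrt2$ et divers problèmes de probabilités en chaîne*, C. R. Acad. Sci. Paris 230 (1950), 591–593.

[9] M. Boshernitzan, *A unique ergodicity of minimal symbolic flows with linear block growth*, J. Analyse Math. 44 (1984/85), 77–96.

[10] Y. Bugeaud and J.-H. Evertse, *On two notions of complexity of algebraic numbers*, Acta Arith. 133 (2008), 221–250.

[11] A. Cobham, *Uniform tag sequences*, Math. Systems Theory 6 (1972), 164–192.

[12] S. Ferenczi, *Rank and symbolic complexity*, Ergodic Theory Dynam. Systems 16 (1996), 663–682.

[13] S. Ferenczi and C. Mauduit, *Transcendence of numbers with a low complexity expansion*, J. Number Theory 67 (1997), 146–161.

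[14] N. J. Fine and H. S. Wilf, *Uniqueness theorems for periodic functions*, Proc. Amer. Math. Soc. 16 (1965), 109–114.

[15] A. H. Lightstone and A. Robinson, *Nonarchimedean Fields and Asymptotic Expansions*, North-Holland, Amsterdam, 1975.

[16] Yu. V. Nesterenko and A. B. Shidlovskii, *On the linear independence of values of E-functions*, Sb. Math. 187 (1996), 1197–1211.

[17] P. Philippon, *Groupes de Galois et nombres automatiques*, J. London Math. Soc. 92 (2015), 596–614.

[18] C. Runge, *Ueber ganzzahlige Lösungen von Gleichungen zwischen zwei Veränderlichen*, J. Reine Angew. Math. 100 (1887), 425–435.

[19] R. Stephan, *The Evertse–Ferretti interval result for a set of weights, and the exponent 1/2 in three complexity bounds*, arXiv:2611.16536.
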